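\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\emb}{emb}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\bR}{\boldsymbol{R}}

\title{Homomorphism Counts and Edge Reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is \emph{edge-reconstructible} if it is determined by the multiset of
its edge-deleted subgraphs. Harary conjectured in 1964 that every graph with at
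least four edges has this property. In 1977, M\"uller proved the conjecture for
$n$-vertex graphs with at least $n \log n$ edges. We lower this threshold to
$20\, n \log\log n$. To the best of our knowledge, this is the first asymptotic
improvement of M\"uller's bound that holds for all graphs.

The result is derived from a theorem on homomorphism indistinguishability: any
two non-isomorphic $n$-vertex graphs of average degree at most $d$ admit
different numbers of homomorphisms from some graph with
$O(n \log (d + \log n))$ edges. For polylogarithmic $d$, this is optimal up to
a factor of order $\log\log n$. The proof individualises a small set of
vertices and reglues the remaining parts according to the role they play,
using homomorphism vectors, as Rattan and Seppelt (2023) did to compare graph spectra
with the Weisfeiler--Leman algorithm.
\end{abstract}

\section{Introduction}

Much of the structure of a graph $G$ is reflected in the numbers $\hom(F,G)$ of
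homomorphisms from other graphs $F$ to $G$. By a theorem of
Lov\'asz~\cite{lovasz67}, these numbers determine $G$ up to isomorphism. If $F$
ranges only over a restricted class, one obtains a relaxation of isomorphism
called \emph{homomorphism indistinguishability} over that class. Cycles yield
cospectrality, graphs of bounded treewidth yield Weisfeiler--Leman
indistinguishability~\cite{dvorak,dgr}, and planar graphs yield quantum
isomorphism~\cite{mr}. It is a basic problem to decide how far the class can be
restricted before the relation ceases to be isomorphism, cf.\@ \cite{ns} for
recent work.

This paper concerns the restriction of the \emph{number of edges} of $F$, which
leads to one of the classical problems of graph theory. The \emph{edge deck} of
a graph $G$ is the multiset of the isomorphism types of the graphs $G-e$ for
$e \in E(G)$. The graph $G$ is \emph{edge-reconstructible} if every graph with
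the same edge deck is isomorphic to $G$. Harary's Edge Reconstruction
Conjecture~\cite{harary} asserts that all graphs with at least four edges are
edge-reconstructible. By a counting argument going back to Kelly~\cite{kelly},
two graphs with $n$ vertices and $m$ edges have the same edge deck if and only
if they are homomorphism indistinguishable over the graphs with fewer than $m$
edges.

The known general results apply to graphs with many edges.
Lov\'asz~\cite{lovasz72} proved the conjecture for $m > \frac12\binom n2$.
M\"uller~\cite{mueller} proved it for $2^{m-1} > n!$ and thus for
$m \geq n \log n$. (Logarithms are to base two throughout.)
Nash-Williams~\cite{nw} distilled a lemma from these proofs, which has since
been combined with various structural assumptions. For instance, an average
degree of order $\log \Delta$ suffices for graphs of maximum degree $\Delta$, a
result of Caunter and Nash-Williams, cf.\@ \cite{bondy}. Claw-free
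graphs~\cite{epy} and large Hamiltonian graphs~\cite{pyber} have been treated in
a similar way. Without such assumptions, the order of magnitude $n \log n$ has,
to the best of our knowledge, not been lowered since 1977. We refer to
\cite{bondy} for a survey.

\subsection{Our Results: Edge reconstruction below M\"uller's bound}

Our first result shows that $o(n \log n)$ edges suffice for edge
reconstruction. It makes no assumption on the degrees or the structure of the
graph.

\begin{theorem}\label{thm:edge}
Every graph with $n \geq 3$ vertices and at least $20\, n \log\log n$ edges is
edge-reconstructible.
\end{theorem}

Thus, a counterexample to Harary's conjecture must have average degree
$O(\log\log n)$ rather than $O(\log n)$. The improvement is asymptotic, and we
have not tried to optimise the constant. The conjecture itself remains open, and
our method does not reach a bound linear in $n$.

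The result persists when many edges are deleted at once. The \emph{$k$-edge
deck} of $G$ is the multiset of the isomorphism types of the graphs obtained
from $G$ by deleting $k$ edges. Godsil, Krasikov, and Roditty~\cite{gkr} showed
that it determines $G$ whenever $2^{m-k} > n!$, see also \cite{ackr}. That is,
it is enough to retain about $n \log n$ edges. For $n \geq 2$ and $d \geq 0$,
put
\[
 \lambda(n,d) \coloneqq \max\{16, \lceil \log n\rceil, \lceil d \rceil\}.
\]

\begin{theorem}\label{thm:kedge}
Let $G$ be a graph with $n \geq 2$ vertices and $m$ edges, and let $k \geq 1$.
If
\[ m-k \geq 16\, n \log \lambda(n, 2m/n), \]
then every graph with the same $k$-edge deck as $G$ is isomorphic to $G$.
\end{theorem}

This improves on the order of magnitude in \cite{gkr} for all graphs with
$n^{1+o(1)}$ edges.

\subsection{Our Results: Distinguishing graphs with few edges}

Both theorems follow from a bound on the size of distinguishing graphs.

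\begin{theorem}\label{thm:main}
Let $G$ and $H$ be non-isomorphic graphs on $n$ vertices, and let $d$ be the
larger of their average degrees. Then there exists a graph $F$ with at most $n$
vertices and at most $16\, n \log \lambda(n,d)$ edges such that
$\hom(F,G) \neq \hom(F,H)$.
\end{theorem}

For $d \leq (\log n)^{O(1)}$, the bound is $O(n \log\log n)$. It cannot be
replaced by $o(n)$, since the bounded-degree graphs of Cai, F\"urer, and
Immerman~\cite{cfi} are homomorphism indistinguishable over all graphs of
treewidth at most $cn$ for some $c>0$, cf.\@ \cite{dvorak}. It is essential that
the treewidth of $F$ is unrestricted. Distinguishing graphs of bounded treewidth
may have to be exponentially large~\cite{lv}.

To explain the proof, we recall M\"uller's argument. Let $F$ be a smallest graph
distinguishing $G$ and $H$. For every set $T$ of edges of $F$, some injection
from $F$ to $G$ or $H$ fails to preserve precisely the edges in $T$. Hence,
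$|E(F)|$ is at most the number of bits needed to describe such an injection.
This is $\log n$ bits per vertex in general. Fewer bits suffice for a vertex
that can be reached from a neighbour whose image has small degree. The
troublesome graphs are those in which many vertices of small degree are
adjacent only to vertices of very large degree. Each such vertex may cost about
$\log n$ bits while contributing only a few edges.

We avoid describing the images of these vertices altogether. To that end, we
use labelled graphs, following the work of Rattan and Seppelt~\cite{rs} on graph spectra,
and two ideas that have analogues there.
The first is to individualise very few vertices and to access the remainder of
the graph only through counts. The second is to record, along with the labels of
a labelled graph, the role that it plays in a decomposition, and to glue only in
ways that respect these roles. The class of decomposed graphs is then closed
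under gluing and can be studied through its homomorphism vectors. Here, this
takes the following form.

\begin{enumerate}
\item \emph{Individualise the hubs.} We label a set $A$ of vertices of $F$ that
contains all vertices of large degree. The components of $F-A$ are the
\emph{pieces}. The role of a piece, its \emph{type}, consists of its shape and
the way it is attached to $A$.

\item \emph{Reglue the pieces.} Changing the multiplicities of the types yields
new graphs with the same hubs. Their homomorphism vectors are entry-wise
products in a space of small dimension. A rank argument shows that there are
only few types per hub.

\item \emph{Count the edges of large pieces.} A large piece has enough edges to
pay for the description of one of its vertices, from which the others are
reached cheaply.

\item \emph{Count the edges of small pieces.} Since there are few types, most
small pieces come in many copies. We delete the same edges from many copies at
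once. The image of a hub then needs many neighbours for each deleted set, and
the average degree of $G$ and $H$ does not allow this.
\end{enumerate}

The main difficulty lies in the second step. Many of the reglued graphs may
distinguish $G$ and $H$, and a priori their contributions could combine to a
matrix of small rank. We rule this out by choosing $F$ and $A$ such that the
number of types is least possible. This choice can be exploited precisely
because the class of decomposed graphs is closed under regluing.

Several ingredients are standard. The correspondence between gluing and
entry-wise products underlies \cite{fls,mr,grs}, and the upper bound on the rank
is the one for the connection matrices of Freedman, Lov\'asz, and
Schrijver~\cite{fls}. Bounding a rank from below by means of a leading monomial
is familiar from the method of partial derivatives~\cite{nisan}. The third step
is a variant of the spanning tree argument of Caunter and Nash-Williams, cf.\@
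\cite{bondy}. What is new is the use of these ranks for reconstruction in the
second step, and the fourth step.

\section{Preliminaries}

All graphs are finite, simple, and undirected. The degree of a vertex $v$ in a
graph $X$ is denoted by $\deg_X(v)$. For a set $T$ of edges or vertices of $F$,
we write $F-T$ for the graph obtained by deleting $T$. Deleting edges does not
remove any vertices. The set $\NN$ contains $0$.

\subsection{Homomorphisms and Embeddings}

A \emph{homomorphism} from $F$ to $X$ is a map $V(F) \to V(X)$ that sends edges
to edges. An \emph{embedding} is an injective homomorphism. Their numbers are
denoted by $\hom(F,X)$ and $\emb(F,X)$. Grouping homomorphisms by their fibres
gives
\begin{equation}\label{eq:quot}
 \hom(F,X) = \sum_{\mathcal{P}} \emb(F/\mathcal{P}, X),
\end{equation}
where $\mathcal{P}$ ranges over the partitions of $V(F)$ into independent sets
and $F/\mathcal{P}$ is the simple graph obtained by identifying each part to a
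single vertex.

\begin{lemma}[Kelly's lemma, cf.\@ \cite{kelly,bondy}]\label{lem:kelly}
Let $G$ and $H$ be graphs with $m$ edges and the same $k$-edge deck, where
$1 \leq k \leq m$. Then $\hom(F,G) = \hom(F,H)$ for every graph $F$ with at most
$m-k$ edges.
\end{lemma}

\begin{proof}
An embedding of $F$ into $G$ survives the deletion of exactly
$\binom{m-|E(F)|}{k} > 0$ sets of $k$ edges. Hence, the $k$-edge deck determines
$\emb(F,G)$. Since quotients of $F$ have no more edges than $F$, it determines
$\hom(F,G)$ by \eqref{eq:quot}.
\end{proof}

\subsection{Labelled Graphs and Homomorphism Vectors}

Let $S$ be a finite set. An \emph{$S$-labelled graph} $\bP$ is a graph $P$ with
$S \subseteq V(P)$. For a graph $X$, its \emph{homomorphism vector}
$\bP_X \in \mathbb{R}^{V(X)^S}$ has as entry at $x \colon S \to V(X)$ the number
of homomorphisms $P \to X$ that extend $x$. The \emph{gluing product}
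$\bP \odot \bP'$ arises from disjoint copies of $P$ and $P'$ by identifying the
two copies of each element of $S$. It is immediate that
\begin{equation}\label{eq:glue}
 (\bP \odot \bP')_X(x) = \bP_X(x)\, \bP'_X(x)
 \qquad\text{and}\qquad
 \hom(P,X) = \sum_{x \in V(X)^S} \bP_X(x).
\end{equation}

\subsection{Minimal Distinguishing Graphs}

Let $G$ and $H$ be non-isomorphic graphs on $n$ vertices. A graph $F$ is
\emph{distinguishing} if $\hom(F,G) \neq \hom(F,H)$. Such graphs exist
by~\cite{lovasz67}. A graph $F'$ is \emph{smaller} than $F$ if it has fewer
edges, or as many edges and fewer vertices. A distinguishing graph is
\emph{minimal} if no smaller graph is distinguishing.

\begin{lemma}\label{lem:minimal}
Let $F$ be a minimal distinguishing graph. Then $\emb(F',G) = \emb(F',H)$ for
all $F'$ smaller than $F$, while $\emb(F,G) \neq \emb(F,H)$. Moreover, $F$ is
connected, has at least one edge, and is isomorphic to a subgraph of $G$ or of
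$H$.
\end{lemma}

\begin{proof}
In \eqref{eq:quot}, every quotient by a non-trivial partition is smaller than
the original graph. The first assertion thus follows by induction on the number
of vertices of $F'$. Applying \eqref{eq:quot} to $F$ then yields
\[ \emb(F,G) - \emb(F,H) = \hom(F,G) - \hom(F,H) \neq 0. \]
In particular, $F$ embeds into $G$ or $H$. Homomorphism counts are
multiplicative over components, so some component of $F$ is distinguishing. By
minimality, it is all of $F$. Edgeless graphs are not distinguishing because $G$
and $H$ have the same number of vertices.
\end{proof}

The next lemma is that of Nash-Williams~\cite{nw}, transferred to minimal
distinguishing graphs. For $T \subseteq E(F)$, a \emph{witness} for $T$ is a
pair $(X,\pi)$ of a graph $X \in \{G,H\}$ and an injection
$\pi \colon V(F) \to V(X)$ such that, for all $uv \in E(F)$,
\[ \pi(u)\pi(v) \in E(X) \iff uv \notin T. \]

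\begin{lemma}\label{lem:nw}
If $F$ is a minimal distinguishing graph, then every $T \subseteq E(F)$ has a
witness.
\end{lemma}

\begin{proof}
Let $N_X(T)$ be the number of $\pi$ such that $(X,\pi)$ is a witness for $T$.
For $U \subseteq E(F)$, it holds that
$\emb(F-U,X) = \sum_{T \subseteq U} N_X(T)$. By M\"obius inversion,
\[ N_X(T) = \sum_{U \subseteq T} (-1)^{|T \setminus U|} \emb(F-U,X). \]
By Lemma~\ref{lem:minimal}, the term for $U = \emptyset$ is the only one that
differs between $X = G$ and $X = H$, and it does differ. Hence,
$N_G(T) \neq N_H(T)$, and one of these numbers is positive.
\end{proof}

A witness determines $T$, and there are at most $2 \cdot n!$ pairs $(X,\pi)$.
Since $2 \cdot n! < n^n$ for $n \geq 3$, this gives M\"uller's bound.

\begin{corollary}[\cite{mueller}]\label{cor:mueller}
If $n \geq 3$, then a minimal distinguishing graph has fewer than $n \log n$
edges.
\end{corollary}

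\section{Hubs, Pieces, and their Types}\label{sec:types}

This section carries out the first two steps of the strategy. In
Section~\ref{sec:decomp}, minimal distinguishing graphs are equipped with a
decomposition. In Section~\ref{sec:reglue}, the decomposed graphs are shown to
be closed under regluing. The resulting bound on the number of types is proved
in Section~\ref{sec:rank}.

Until the end of Section~\ref{sec:small}, fix $G$, $H$, $n$, and $d$ as in
Theorem~\ref{thm:main}, and write $\lambda \coloneqq \lambda(n,d)$. We shall use
that $n \geq 2$ and
\begin{equation}\label{eq:lambda}
 \lambda \geq 16, \qquad n \leq 2^\lambda, \qquad
 \sum_{v \in V(X)} \deg_X(v) \leq \lambda n \quad\text{for } X \in \{G,H\}.
\end{equation}

\subsection{Decomposed Graphs}\label{sec:decomp}

\begin{definition}\label{def:decomp}
A \emph{decomposed graph} is a pair $(F,A)$ of a minimal distinguishing graph
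$F$ and a set $A \subseteq V(F)$ of \emph{hubs} such that
\begin{enumerate}
\item[(D1)] $|A| \leq n/\lambda^4$, and
\item[(D2)] $\deg_F(v) \leq \lambda^5$ for all $v \in V(F) \setminus A$.
\end{enumerate}
\end{definition}

Decomposed graphs exist. Indeed, by Lemma~\ref{lem:minimal} and
\eqref{eq:lambda}, a minimal distinguishing graph has at most $n/\lambda^4$
vertices of degree greater than $\lambda^5$, and these can be taken as hubs.
Note that the definition does not require hubs to have large degree.

\begin{definition}
Let $(F,A)$ be a decomposed graph. A \emph{piece} is the vertex set $C$ of a
component of $F-A$. The \emph{edges of $C$} are the edges of $F$ with at least
one end in $C$. The \emph{attachments} of $C$ are the hubs with a neighbour in
$C$. Two pieces $C$ and $C'$ have the same \emph{type} if some bijection
$C \to C'$, extended by the identity on $A$, maps the edges of $C$ onto the
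edges of $C'$.
\end{definition}

Distinct pieces have no edges in common. For a type $t$ that occurs in $(F,A)$,
let $\mu_t$ denote the number of pieces of type $t$. These pieces have the same
number $s_t$ of vertices, the same number $e_t$ of edges, and the same set $S_t$
of attachments. Clearly, $|S_t| \leq e_t$.

From now on, fix a decomposed graph $(F,A)$ \emph{in which the number of
distinct types is least possible}.

\subsection{Regluing}\label{sec:reglue}

Let $t_1, \dots, t_r$ be distinct types occurring in $(F,A)$, and let
$S \coloneqq S_{t_1} \cup \dots \cup S_{t_r}$. Let $\bR$ be the $S$-labelled
graph obtained from $F$ by deleting all pieces of these types. For each $i$,
choose a piece $C_i$ of type $t_i$, and let $\bP^i$ be the $S$-labelled graph on
$S \cup C_i$ whose edges are the edges of $C_i$. For $\alpha \in \NN^r$, let
$F_\alpha$ be the graph obtained by gluing $\bR$ and $\alpha_i$ copies of
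$\bP^i$ for each $i$. Then
\begin{equation}\label{eq:size}
 |E(F_\alpha)| = |E(R)| + \sum_{i=1}^r \alpha_i e_{t_i}
 \qquad\text{and}\qquad
 |V(F_\alpha)| = |V(R)| + \sum_{i=1}^r \alpha_i s_{t_i},
\end{equation}
and $F_\alpha \cong F$ for $\alpha = (\mu_{t_1}, \dots, \mu_{t_r})$.

\begin{lemma}\label{lem:reglue}
If $F_\alpha$ is a minimal distinguishing graph, then $\alpha_i \geq 1$ for all
$i$.
\end{lemma}

\begin{proof}
The set $A$ is contained in $V(R) \subseteq V(F_\alpha)$ and satisfies (D1).
Every vertex of $F_\alpha$ outside $A$ has the same degree as the vertex of $F$
of which it is a copy, so (D2) holds as well. Hence, $(F_\alpha,A)$ is a
decomposed graph. Its pieces are those of $(F,A)$ that lie in $R$, together with
$\alpha_i$ pieces of type $t_i$ for each $i$. If some $\alpha_i$ were zero, then
$(F_\alpha,A)$ would have fewer types than $(F,A)$.
\end{proof}

\subsection{The Number of Types}\label{sec:rank}

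\begin{proposition}\label{prop:rank}
If $t_1, \dots, t_r$ are distinct types occurring in $(F,A)$ and
$S = S_{t_1} \cup \dots \cup S_{t_r}$, then $r \leq 1 + |S| \log n$.
\end{proposition}

\begin{proof}
For $\alpha \in \NN^r$, put
$f(\alpha) \coloneqq \hom(F_\alpha,G) - \hom(F_\alpha,H)$. Let $\Omega$ be the
set of pairs $(X,x)$ with $X \in \{G,H\}$ and $x \in V(X)^S$, so that
$|\Omega| = 2n^{|S|}$. For $\omega = (X,x) \in \Omega$, let
$p_i(\omega) \coloneqq \bP^i_X(x)$, and let $w(\omega)$ be $\bR_X(x)$ if $X = G$
and $-\bR_X(x)$ if $X = H$. By \eqref{eq:glue}, with the convention $0^0 = 1$,
\begin{equation}\label{eq:f}
 f(\alpha) = \sum_{\omega \in \Omega} w(\omega)
 \prod_{i=1}^r p_i(\omega)^{\alpha_i}.
\end{equation}

Order $\NN^r$ by comparing the tuples
$(|E(F_\alpha)|, |V(F_\alpha)|, \alpha_1, \dots, \alpha_r)$ lexicographically.
This is a well-order $\prec$. By \eqref{eq:size}, whether $\alpha \prec \alpha'$
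depends only on the difference $\alpha - \alpha'$. Let $\alpha^*$ be the
$\prec$-least vector with $f(\alpha^*) \neq 0$. It exists and is at most
$(\mu_{t_1}, \dots, \mu_{t_r})$ because $F$ is distinguishing. Thus,
$F_{\alpha^*}$ is distinguishing, and $F$ is not smaller than $F_{\alpha^*}$.
It follows that $F_{\alpha^*}$ is a minimal distinguishing graph. By
Lemma~\ref{lem:reglue}, all entries of $\alpha^*$ are positive.

Therefore, $\alpha^* - \gamma \in \NN^r$ for all $\gamma \in \{0,1\}^r$, and a
matrix $M$ with rows and columns indexed by $\{0,1\}^r$ is defined by
\[ M(\beta,\gamma) \coloneqq f(\beta + \alpha^* - \gamma). \]
If $\beta \prec \gamma$, then $\beta + \alpha^* - \gamma \prec \alpha^*$ and
hence $M(\beta,\gamma) = 0$. All diagonal entries equal $f(\alpha^*) \neq 0$. So
$M$ is triangular and has rank $2^r$. On the other hand, by \eqref{eq:f},
\[
 M(\beta,\gamma) = \sum_{\omega \in \Omega} w(\omega)
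 \Bigl(\prod_{i=1}^r p_i(\omega)^{\beta_i}\Bigr)
 \Bigl(\prod_{i=1}^r p_i(\omega)^{\alpha^*_i - \gamma_i}\Bigr).
\]
Hence, $M$ is a sum of $|\Omega|$ matrices of rank at most one, and
$2^r \leq 2n^{|S|}$.
\end{proof}

Proposition~\ref{prop:rank} applies to every set of types. This makes it
possible to distribute the types evenly among the hubs.

\begin{corollary}\label{cor:hall}
To every type $t$ with $S_t \neq \emptyset$ one can assign a hub $a_t \in S_t$
such that every hub is assigned to at most $2\lambda$ types.
\end{corollary}

\begin{proof}
Consider $r \geq 1$ such types, and let $S \neq \emptyset$ be the union of their
sets of attachments. By Proposition~\ref{prop:rank} and \eqref{eq:lambda},
$r \leq 1 + \lambda|S| \leq 2\lambda|S|$. This is Hall's condition for matching
the types into a set containing $2\lambda$ copies of every hub.
\end{proof}

\section{The Number of Edges}\label{sec:edges}

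It remains to count the edges of $F$. A piece is \emph{large} if it has at least
$4\lambda$ edges, and \emph{small} otherwise. A small piece of type $t$ is
\emph{dense} if
\[ e_t \geq 13\, s_t \log \lambda. \]
The same words are used for types. Large pieces are treated in
Section~\ref{sec:large} and dense pieces in Section~\ref{sec:small}. The
remaining pieces have few edges by definition. The theorems are deduced in
Section~\ref{sec:proofs}.

\subsection{Large Pieces}\label{sec:large}

Let $n_1$ be the total number of vertices in large pieces. Let $E_1$ consist of
the edges of the large pieces and the edges with both ends in $A$.

\begin{lemma}\label{lem:large}
$|E_1| \leq 10\, n_1 \log \lambda + 4n$.
\end{lemma}

\begin{proof}
Let $U$ be the union of $A$ and the large pieces. Choose a rooted spanning tree
of every large piece. Let $Z$ be the set of tree edges and $\rho$ the number of
roots. Then $|Z| \leq n_1$ and $\rho \leq |E_1|/(4\lambda)$.

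By Lemma~\ref{lem:nw}, every $T \subseteq E_1 \setminus Z$ has a witness
$(X,\pi)$. All edges in $E_1$ have both ends in $U$, so $T$ is determined by $X$
and $\pi|_U$. Consequently,
\begin{equation}\label{eq:count}
 2^{|E_1| - n_1} \leq |\Phi_G| + |\Phi_H|,
\end{equation}
where $\Phi_X$ is the set of injections $U \to V(X)$ that map the edges in $Z$
to edges of $X$.

To bound $|\Phi_X|$, generate a map $U \to V(X)$ at random. Send every hub and
every root to a uniformly random vertex. Then, descending the trees, send every
other vertex $v$ to a uniformly random neighbour of the image of its parent
$\hat v$, and abort if there is none. A given $\varphi \in \Phi_X$ is obtained
with probability
\[ n^{-|A|-\rho} \prod_v \deg_X(\varphi(\hat v))^{-1}, \]
where $v$ ranges over the non-root vertices of the trees. By \eqref{eq:lambda},
at most $n/\lambda^6$ vertices of $X$ have degree greater than $\lambda^7$. Each
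of them is the image of at most one tree vertex, which has at most $\lambda^5$
children by (D2). So $\deg_X(\varphi(\hat v)) \leq \lambda^7$ for all but at
most $n/\lambda$ of the vertices $v$, and the remaining degrees are at most $n$.
Since the probabilities sum to at most one,
\[ |\Phi_X| \leq n^{|A| + \rho + n/\lambda}\, \lambda^{7n_1}. \]
Substituting this into \eqref{eq:count} and using (D1) and
$\log n \leq \lambda$ yields
\[
 |E_1| - n_1 \leq 1 + \frac{n}{\lambda^3} + \frac{|E_1|}{4} + n
 + 7 n_1 \log \lambda.
\]
As $n_1 \leq n$ and $1 + n/\lambda^3 \leq n$, it follows that
$\frac34 |E_1| \leq 7 n_1 \log \lambda + 3n$.
\end{proof}

\subsection{Dense Pieces}\label{sec:small}

\begin{lemma}\label{lem:small}
If $|E(F)| \geq 4\lambda$, then the dense pieces have at most $7n$ edges in
total.
\end{lemma}

\begin{proof}
Since $F$ is connected, a piece without attachments is all of $F$ and hence
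large. So every dense type $t$ has $S_t \neq \emptyset$ and is assigned a hub
$a_t$ by Corollary~\ref{cor:hall}. By (D1), there are at most
$2\lambda|A| \leq 2n/\lambda^3$ dense types. Recall that $e_t < 4\lambda$ for
each of them. The dense types with $\mu_t < 4\lambda$ thus account for at most
\begin{equation}\label{eq:rare}
 \frac{2n}{\lambda^3} \cdot 4\lambda \cdot 4\lambda
 = \frac{32n}{\lambda} \leq 2n
\end{equation}
edges. Let $\mathcal{D}$ be the set of dense types with $\mu_t \geq 4\lambda$.

For $t \in \mathcal{D}$, fix a piece $C_t$ of type $t$. Identify every piece of
type $t$ with $C_t$ by a bijection as in the definition of types. Choose an edge
from $a_t$ to a vertex of $C_t$, and a spanning tree of $C_t$ rooted at that
vertex. These $s_t$ edges are called \emph{fixed}. The other $e_t - s_t$ edges
of $C_t$ are \emph{free}. A \emph{pattern} of type $t$ is a set of free edges.
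Furthermore, select $4\lambda$ disjoint \emph{groups} of pieces of type $t$,
each consisting of
\begin{equation}\label{eq:g}
 g_t \coloneqq \left\lfloor \frac{\mu_t}{4\lambda} \right\rfloor
 \geq \frac{\mu_t}{8\lambda}
\end{equation}
pieces.

Call a triple $(t,X,\sigma)$ \emph{admissible} if $t \in \mathcal{D}$,
$X \in \{G,H\}$, and $\sigma \colon S_t \to V(X)$ satisfies
\[ \deg_X(\sigma(a_t)) \leq \lambda^4 \mu_t. \]
A \emph{placement} for such a triple is a map $\psi \colon C_t \to V(X)$ such
that all its values have degree at most $\lambda^4$ and $\sigma \cup \psi$ maps
the fixed edges to edges of $X$. The pattern of $\psi$ is the set of free edges
that $\sigma \cup \psi$ does not map to edges of $X$. A pattern is
\emph{popular} for $(t,X,\sigma)$ if it is the pattern of at least $g_t/2$
placements.

\begin{claim}\label{cl:popular}
For every admissible triple $(t,X,\sigma)$, at most a fraction $2^{-e_t/2}$ of
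the patterns of type $t$ is popular.
\end{claim}

\begin{proof}[Proof of Claim]
A placement has at most $\lambda^4\mu_t$ options for the root. Descending the
tree, it has at most $\lambda^4$ options for every other vertex. So there are at
most $\mu_t \lambda^{4s_t}$ placements. By \eqref{eq:g}, the number of popular
patterns is at most
\[
 \frac{\mu_t \lambda^{4s_t}}{g_t/2} \leq 16\, \lambda^{4s_t+1}
 \leq \lambda^{6s_t}.
\]
There are $2^{e_t - s_t}$ patterns in total. Since $\log \lambda \geq 4$ and $t$
is dense,
\[
 6 s_t \log \lambda + s_t \leq \tfrac{25}{4}\, s_t \log \lambda
 \leq e_t/2. \qedhere
\]
\end{proof}

\begin{claim}\label{cl:choice}
There exist patterns $Q_{t,1}, \dots, Q_{t,4\lambda}$ of type $t$ for each
$t \in \mathcal{D}$ such that, for every admissible triple $(t,X,\sigma)$, at
least one of $Q_{t,1}, \dots, Q_{t,4\lambda}$ is not popular.
\end{claim}

\begin{proof}[Proof of Claim]
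Choose all patterns independently and uniformly at random. By
Claim~\ref{cl:popular}, the condition fails for a given triple with probability
at most $2^{-2\lambda e_t}$. For given $t$, there are at most
$2n^{|S_t|} \leq 2 \cdot 2^{\lambda e_t}$ admissible triples. Moreover,
$e_t \geq 2$ and $|\mathcal{D}| \leq n \leq 2^\lambda$. The probability of a
failure is therefore at most
\[
 \sum_{t \in \mathcal{D}} 2 \cdot 2^{-\lambda e_t} \leq 2^{1-\lambda} < 1.
 \qedhere
\]
\end{proof}

Fix patterns as in Claim~\ref{cl:choice}. Let $T \subseteq E(F)$ consist of the
copies of $Q_{t,i}$ in all pieces of the $i$-th group of type $t$, for all
$t \in \mathcal{D}$ and $1 \leq i \leq 4\lambda$. By Lemma~\ref{lem:nw}, $T$ has
a witness $(X,\pi)$. Call a piece \emph{spoilt} if it contains a vertex $v$ with
$\deg_X(\pi(v)) > \lambda^4$.

\begin{claim}\label{cl:bad}
Every $t \in \mathcal{D}$ satisfies at least one of the following conditions:
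\begin{enumerate}
\item[(a)] $\deg_X(\pi(a_t)) > \lambda^4 \mu_t$,
\item[(b)] more than $g_t/2$ pieces of type $t$ are spoilt.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that $t$ satisfies neither. Then $(t,X,\pi|_{S_t})$ is admissible, and
every group of type $t$ contains at least $g_t/2$ pieces that are not spoilt.
Let $C$ be such a piece in the $i$-th group. The edges of $C$ that lie in $T$
are precisely those of its copy of $Q_{t,i}$. As $(X,\pi)$ is a witness for $T$,
the restriction $\pi|_C$, regarded as a map on $C_t$, is a placement with
pattern $Q_{t,i}$. Distinct pieces yield distinct placements because $\pi$ is
injective. Hence, $Q_{t,i}$ is popular for every $i$, contradicting
Claim~\ref{cl:choice}.
\end{proof}

Consider first the types satisfying (a). Every hub is assigned to at most
$2\lambda$ types, and $\pi$ is injective. By \eqref{eq:lambda},
\[
 \sum_{t \text{ satisfying (a)}} \mu_t
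 \leq \frac{1}{\lambda^4} \sum_{t \in \mathcal{D}} \deg_X(\pi(a_t))
 \leq \frac{2\lambda \cdot \lambda n}{\lambda^4} = \frac{2n}{\lambda^2}.
\]
Now consider the types satisfying (b). By \eqref{eq:lambda}, at most
$n/\lambda^3$ vertices of $X$ have degree greater than $\lambda^4$. Since the
pieces are disjoint and $\pi$ is injective, at most $n/\lambda^3$ pieces are
spoilt. By \eqref{eq:g},
\[
 \sum_{t \text{ satisfying (b)}} \mu_t
 \leq 16\lambda \sum_{t \text{ satisfying (b)}} \frac{g_t}{2}
 \leq \frac{16n}{\lambda^2}.
\]
By Claim~\ref{cl:bad}, there are thus at most $18n/\lambda^2$ pieces with a type
in $\mathcal{D}$. They have at most $72n/\lambda \leq 5n$ edges. Together with
\eqref{eq:rare}, this proves the lemma.
\end{proof}

\subsection{Proofs of the Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(F,A)$ be the decomposed graph fixed in Section~\ref{sec:decomp}. The graph
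$F$ is distinguishing and has at most $n$ vertices by Lemma~\ref{lem:minimal}.
Note that $\lambda \leq \max\{16,n\} \leq 8n$. So if $|E(F)| < 4\lambda$, then
$|E(F)| < 32n \leq 16\, n \log \lambda$.

Suppose now that $|E(F)| \geq 4\lambda$. Every edge of $F$ lies in $E_1$ or is
an edge of a small piece. The small pieces that are not dense have at most
$n - n_1$ vertices and hence at most $13 (n-n_1) \log \lambda$ edges. By
Lemmata~\ref{lem:large} and~\ref{lem:small},
\[
 |E(F)| \leq 10\, n_1 \log \lambda + 4n + 7n + 13 (n-n_1) \log \lambda
 \leq 13\, n \log \lambda + 11 n.
\]
Since $\log \lambda \geq 4$, this is at most $16\, n \log \lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kedge}]
A graph $H$ with the same $k$-edge deck as $G$ has $n$ vertices and $m$ edges.
By Lemma~\ref{lem:kelly}, $\hom(F,G) = \hom(F,H)$ for all $F$ with at most
$16\, n \log \lambda(n,2m/n)$ edges. By Theorem~\ref{thm:main}, $G \cong H$.
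\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $G$ have $n \geq 3$ vertices and $m \geq 20\, n \log\log n$ edges. Suppose
that $H \not\cong G$ has the same edge deck. Then $H$ has $n$ vertices and $m$
edges as well. By Lemma~\ref{lem:kelly}, every distinguishing graph has at least
$m$ edges.

Corollary~\ref{cor:mueller} gives $m < n \log n$ and thus
$20 \log\log n < \log n$. The function $x \mapsto 20 \log x - x$ is concave and
is positive at $x = \log 3$ and at $x = 128$. Hence, $\log n > 128$, that is,
$\log\log n > 7$. Furthermore, $2m/n < 2 \log n$, so
$\lambda(n,2m/n) \leq 3 \log n$. By Theorem~\ref{thm:main},
\[
 m \leq 16\, n (\log\log n + \log 3) < 20\, n \log\log n,
\]
where the last step uses $16 \log 3 < 26 < 4 \log\log n$. This is a
contradiction.
\end{proof}

\section{Conclusion}

We showed that $O(n \log\log n)$ edges guarantee edge-reconstructibility, which
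lowers the threshold $n \log n$ of \cite{mueller}. More generally, graphs of
polylogarithmic average degree are determined by the homomorphism counts from
graphs with $O(n \log\log n)$ edges. The gain comes from individualising only
the hubs and treating the pieces attached to them through their homomorphism
vectors.

Two questions remain open. The first is whether a sufficiently large constant
average degree guarantees edge-reconstructibility. In our proof, the factor
$\log\log n$ arises because individualising a hub costs $\log n$ bits, while a
piece with $e$ edges offers at most $2^e$ patterns. Removing it seems to require
a cheaper description of the images of the hubs. The second is whether the
dependence on the average degree in Theorem~\ref{thm:main} is necessary, that
is, whether all $n$-vertex graphs are determined by the homomorphism counts from
graphs with $o(n \log n)$ edges.

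\begin{thebibliography}{99}
\small

\bibitem{ackr}
Noga Alon, Yair Caro, Ilia Krasikov, and Yehuda Roditty.
Combinatorial reconstruction problems.
\emph{J. Combin. Theory Ser. B}, 47(2):153--161, 1989.

\bibitem{bondy}
J.~Adrian Bondy.
A graph reconstructor's manual.
In \emph{Surveys in Combinatorics, 1991}, London Math. Soc. Lecture Note Ser.
166, pages 221--252. Cambridge University Press, 1991.

\bibitem{cfi}
Jin-Yi Cai, Martin F\"urer, and Neil Immerman.
An optimal lower bound on the number of variables for graph identification.
\emph{Combinatorica}, 12(4):389--410, 1992.

\bibitem{dgr}
Holger Dell, Martin Grohe, and Gaurav Rattan.
Lov\'asz meets Weisfeiler and Leman.
In \emph{ICALP 2018}, LIPIcs 107, pages 40:1--40:14, 2018.

\bibitem{dvorak}
Zden\v{e}k Dvo\v{r}\'ak.
On recognizing graphs by numbers of homomorphisms.
\emph{J. Graph Theory}, 64(4):330--342, 2010.

\bibitem{epy}
Mark~N. Ellingham, L\'aszl\'o Pyber, and Xingxing Yu.
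Claw-free graphs are edge reconstructible.
\emph{J. Graph Theory}, 12(3):445--451, 1988.

\bibitem{fls}
Michael Freedman, L\'aszl\'o Lov\'asz, and Alexander Schrijver.
Reflection positivity, rank connectivity, and homomorphism of graphs.
\emph{J. Amer. Math. Soc.}, 20(1):37--51, 2007.

\bibitem{gkr}
Chris~D. Godsil, Ilia Krasikov, and Yehuda Roditty.
Reconstructing graphs from their $k$-edge deleted subgraphs.
\emph{J. Combin. Theory Ser. B}, 43(3):360--363, 1987.

\bibitem{grs}
Martin Grohe, Gaurav Rattan, and Tim Seppelt.
Homomorphism tensors and linear equations.
In \emph{ICALP 2022}, LIPIcs 229, article 70, 2022.

\bibitem{harary}
Frank Harary.
On the reconstruction of a graph from a collection of subgraphs.
In \emph{Theory of Graphs and its Applications (Smolenice, 1963)},
pages 47--52. Czechoslovak Academy of Sciences, 1964.

\bibitem{kelly}
Paul~J. Kelly.
A congruence theorem for trees.
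\emph{Pacific J. Math.}, 7:961--968, 1957.

\bibitem{lv}
Moritz Lichter and Harry Vinall-Smeeth.
An almost-tight size lower bound for bounded treewidth
homomorphism-distinguishability.
arXiv:2611.03579, 2026.

\bibitem{lovasz67}
L\'aszl\'o Lov\'asz.
Operations with structures.
\emph{Acta Math. Acad. Sci. Hungar.}, 18:321--328, 1967.

\bibitem{lovasz72}
L\'aszl\'o Lov\'asz.
A note on the line reconstruction problem.
\emph{J. Combin. Theory Ser. B}, 13:309--310, 1972.

\bibitem{mr}
Laura Man\v{c}inska and David~E. Roberson.
Quantum isomorphism is equivalent to equality of homomorphism counts from planar
graphs.
In \emph{FOCS 2020}, pages 661--672, 2020.

\bibitem{mueller}
Vladim\'ir M\"uller.
The edge reconstruction hypothesis is true for graphs with more than
$n \cdot \log_2 n$ edges.
\emph{J. Combin. Theory Ser. B}, 22(3):281--283, 1977.

\bibitem{nw}
Crispin St.~J.~A. Nash-Williams.
The reconstruction problem.
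In \emph{Selected Topics in Graph Theory}, pages 205--236. Academic Press, 1978.

\bibitem{ns}
Daniel Neuen and Tim Seppelt.
Distinguishing graphs by counting homomorphisms from sparse graphs.
In \emph{LICS 2026}. arXiv:2601.18602.

\bibitem{nisan}
Noam Nisan and Avi Wigderson.
Lower bounds on arithmetic circuits via partial derivatives.
\emph{Comput. Complexity}, 6(3):217--234, 1997.

\bibitem{pyber}
L\'aszl\'o Pyber.
The edge-reconstruction of Hamiltonian graphs.
\emph{J. Graph Theory}, 14(2):173--179, 1990.

\bibitem{rs}
Gaurav Rattan and Tim Seppelt.
Weisfeiler--Leman and graph spectra.
In \emph{SODA 2023}, pages 2268--2285, 2023. arXiv:2103.02972.

\end{thebibliography}

\end{document}
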